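\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{{\rm i}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\We}{\mathsf{W}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On instability of rotating anti-de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the linearized Einstein equations on four dimensional Kerr--anti-de Sitter black holes, with the conformal boundary held fixed. We prove that every black hole violating the Hawking--Reall bound, extremal or not, has infinitely many exponentially growing modes which are not pure gauge. The same holds for Maxwell fields. The growth comes from a Fermi golden rule for trapped modes of negative Krein signature. We do not treat the nonlinear problem.
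\end{abstract}

\maketitle

\section{Introduction}

A black hole in anti-de Sitter space is expected to be unstable when its horizon rotates faster than light can circle the conformal boundary. This expectation goes back to Hawking and Reall \cite{HR}. We prove it for linear gravitational perturbations of the Kerr--anti-de Sitter (Kerr--AdS) family, in the whole range of parameters where it was predicted. The energy associated with the horizon is strongly indefinite there. Our guide is the treatment of another strongly indefinite problem, the nonlinear Dirac equation, by Boussaid and Cuccagna \cite{BC}.

\subsection{The linearized Einstein equations}
We normalize the cosmological constant to $-3$. For $0<a<1$ and $M>0$ the Kerr--AdS metric is
\begin{equation}\label{eq:metric}
g=-\frac{\Delta}{\Sigma}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\phi\Big)^2+\frac{\Sigma}{\Delta}dr^2+\frac{\Sigma}{\Delta_\theta}d\theta^2+\frac{\Delta_\theta\sin^2\theta}{\Sigma}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\phi\Big)^2,
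\end{equation}
where
\[
\Delta=(r^2+a^2)(1+r^2)-2Mr,\quad \Delta_\theta=1-a^2\cos^2\theta,\quad \Sigma=r^2+a^2\cos^2\theta,\quad \Xi=1-a^2 .
\]
The exterior is the region $r>r_+$, with $r_+$ the largest root of $\Delta$. In the coordinates
\begin{equation}\label{eq:star}
t_*=t+\int\frac{r^2+a^2}{\Delta}\,dr,\qquad \phi_*=\phi+\int\frac{a\Xi}{\Delta}\,dr
\end{equation}
the metric extends smoothly to the future horizon $r=r_+$. With $z=1/r$, the metric $z^2g$ extends smoothly to the conformal boundary $\scri=\{z=0\}$. The angular velocity of the horizon, measured in a frame which does not rotate on $\scri$, is
\[
\Omega=\frac{a(1+r_+^2)}{r_+^2+a^2}.
\]
The Hawking--Reall bound is $\Omega\le1$, that is $r_+^2\ge a$.

We look for symmetric two-tensors $h$ such that
\begin{equation}\label{eq:Einstein}
\frac{d}{d\eta}\Big|_{\eta=0}\mathrm{Ric}(g+\eta h)+3h=0,\qquad z^2h\ \text{ is smooth up to $\scri$ and vanishes on $\scri$}.
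\end{equation}
This is the usual reflecting boundary condition, which leaves the conformal metric of $\scri$ unchanged. A complex tensor field is a \emph{mode of type $(\omega,m)$} if it is smooth up to the future horizon and its Lie derivatives along $\partial_t$ and $\partial_\phi$ are $-\im\omega$ and $\im m$ times itself. A mode grows if $\Im\omega>0$.

\subsection{State of the art}
In the physics literature the instability was obtained by matched asymptotics for small black holes \cite{CD}. It was also found for equally spinning black holes in higher odd dimensions \cite{KLR}, where large angular momentum is already used. Boundary conditions for gravitational modes of \eqref{eq:metric} were worked out in \cite{DS}, and the modes were computed numerically in \cite{CDHLS}.

Green, Hollands, Ishibashi and Wald \cite{GHIW} showed that perturbations with negative canonical energy exist when $\Omega>1$. Such perturbations cannot settle down to a stationary state, but the argument does not show that they grow.

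Growing modes have been constructed rigorously for the Klein--Gordon equation. Dold \cite{Dold}, following the method of Shlapentokh-Rothman \cite{SR} for Kerr, found them on some Kerr--AdS metric for each admissible mass. He also found them for an open set of masses on each metric with $\Omega>1$. His modes bifurcate from real ones as the mass varies, a freedom which \eqref{eq:Einstein} does not have. For $\Omega<1$, quasimodes and long lived modes of scalar fields were constructed in \cite{HS,Gannot}.

For gravity the closest rigorous work is by Graf and Holzegel \cite{GH}. They study the pair of Teukolsky equations with the coupled boundary conditions of \cite{HLSW}. They exclude real modes which are not stationary with respect to the horizon, and they prove mode stability under the Hawking--Reall bound when $a$ is small. To our knowledge the existence of growing solutions of \eqref{eq:Einstein} for all $\Omega>1$ has remained open.

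\subsection{Hypotheses}
We use two hypotheses.
\begin{enumerate}[label={\bf(H:\arabic*)},ref={\bf(H:\arabic*)}]
\item\label{H1} We have $0<a<1$, and $\Delta$ has a positive root. The largest root $r_+$ may be simple or double.
\item\label{H2} The Hawking--Reall bound fails: $r_+^2<a$.
\end{enumerate}

\begin{remark}\label{rem:extremal}
The case $a<0$ is obtained by $\phi\to-\phi$, and other negative cosmological constants by scaling. If $r_+$ is a double root, then $3r_+^4+(1+a^2)r_+^2=a^2$. So extremal black holes always satisfy \ref{H2}.
\end{remark}

Set $k(r)=r^2-a$ and $r_0=2M/(1+a)^2$. Then
\begin{equation}\label{eq:basic}
\Delta-k^2=(1+a)^2\,r(r-r_0).
\end{equation}
In particular $r_+<r_0$ whenever $r_+^2\ne a$, and in that case we define
\begin{equation}\label{eq:J}
J=\Xi\int_{r_0}^\infty\frac{\sqrt{r(r-r_0)}}{\Delta}\,dr\in(0,\infty).
\end{equation}

\subsection{Main results}
\begin{theorem}\label{th:main}
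Assume \ref{H1}--\ref{H2} and fix integers $j,p\ge0$. For every sufficiently large integer $m$ there is a mode $h$ of type $(\omega,m)$ which solves \eqref{eq:Einstein}, and
\begin{equation}\label{eq:freq}
\Re\omega=(1-a)m+j+p+1+o(1),\qquad \Im\omega=e^{-2Jm+O(\log m)}>0 .
\end{equation}
The gauge invariant curvature component $\mathfrak c_2[h]$ defined in \eqref{eq:curv} is not identically zero. In particular $h$ is not of the form $\mathcal L_Zg$.
\end{theorem}

\begin{remark}
The tensor $\Re h$ is a real solution whose gauge invariant curvature grows like $e^{t_*\Im\omega}$. By varying $p$ we see that the number of growing modes with azimuthal number $m$ tends to infinity with $m$.
\end{remark}

The same proof applies to lower spins.

\begin{theorem}\label{th:lower}
Under the hypotheses of Theorem \ref{th:main}, for all large $m$ each of the following problems has a mode whose frequency satisfies \eqref{eq:freq}.
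\begin{itemize}
\item[(1)] The Maxwell equations $d\star dA=0$, with $dA\neq0$, where $A$ is smooth up to $\scri$ and its pullback to $\scri$ vanishes.
\item[(2)] The conformal wave equation $(\Box_g+2)\Phi=0$, with $\Phi\ne0$, where $r\Phi$ is smooth up to $\scri$. On $\scri$ we have $r\Phi=0$ if $p$ is odd, and $\partial_z(r\Phi)=0$ if $p$ is even.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:sharp}
If $r_+^2>a$, the proof gives the same modes with $\Im\omega=-e^{-2Jm+O(\log m)}$. So their growth rate changes sign exactly at the Hawking--Reall bound. We make no claim about other modes in that range, about the case $r_+^2=a$, or about nonlinear instability.
\end{remark}

We describe the mechanism. In \cite{BC} a discrete mode is coupled to radiation, and the Fermi golden rule gives this coupling a definite sign. The mode is then damped or excited according to its Krein signature, and no coercivity of the energy is needed.

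Here the discrete modes live at $r\sim\sqrt m$, and the radiation is what falls through the horizon. The signature of the modes is the sign of their frequency with respect to the Killing generator of the horizon. This is the sign of $k(r_+)$, which is negative under \ref{H2}. In \cite{BC} the golden rule is nonlinear and its nondegeneracy is a hypothesis. Ours is linear and exponentially small, and we prove that it is nondegenerate.

Two difficulties are specific to nonzero spin. The first is that the radial potential is complex, so the flux has no obvious sign. We use the current which pairs opposite spins, and we determine its phase by the Teukolsky--Starobinsky identity. This way of computing fluxes comes from \cite{TP} and is used on Kerr--AdS in \cite{GH}.

The second difficulty is to produce a metric satisfying the boundary condition. We subtract two solutions, in opposite radiation gauges, which are mirror images of each other across $\scri$ to first order.

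\subsection{Notation and preliminaries}
Throughout, $s\in\{0,1,2\}$ is the spin and $\sigma=\pm s$. We set
\[
y=a\cos\theta,\quad \zeta=r-\im y,\quad P=(a^2-y^2)(1-y^2),\quad \varepsilon=\operatorname{sign}(a-r_+^2),
\]
\[
\mu=(1-a)m,\quad \omega=\mu+\nu,\quad \nu_*=j+p+1,\quad \mathbb D=\{\nu\in\C:|\nu-\nu_*|\le1/2\},
\]
and
\begin{equation}\label{eq:KL}
\begin{aligned}
K&=(r^2+a^2)\omega-a\Xi m=\mu k+\nu(r^2+a^2),\\
L&=(a^2-y^2)\omega-a\Xi m=-\mu(a+y^2)+\nu(a^2-y^2).
\end{aligned}
\end{equation}
A prime denotes the derivative of a function of one variable. Limits and the symbols $O$, $o$ refer to $m\to\infty$ unless another variable is displayed. They are uniform in $\nu\in\mathbb D$.

\subsection{Structure of the article}
Section \ref{sec:setup} recalls the Hertz potentials and two symmetries. Section \ref{sec:reform} reduces both theorems to a radial eigenvalue problem. Sections \ref{sec:angular} and \ref{sec:radial} analyze the angular and radial equations for large $m$. Section \ref{sec:FGR} proves the Fermi golden rule and concludes. The Appendix contains the one step which is different for extremal black holes.

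\section{Set up and symmetries}\label{sec:setup}

\subsection{Set up}
The separated Teukolsky equations \cite{Teu,CM} are $\mathcal R_\sigma\psi=0$ and $\mathcal AS=\lambda S$, where
\begin{align}
\mathcal R_\sigma&=\partial_r\Delta\partial_r+\frac{(K-\im\sigma\Delta'/2)^2}{\Delta}+2\im\sigma K'+(4s^2+2)r^2-\lambda,\label{eq:R}\\
\mathcal A&=-\partial_yP\partial_y+\frac{(L-sP'/2)^2}{P}+2sL'-(4s^2+2)y^2.\label{eq:A}
\end{align}
For $m\ge s$ we call $S$ \emph{regular} if it equals $(a-y)^{(m-s)/2}(a+y)^{(m+s)/2}$ times a function analytic on $[-a,a]$. Then $Se^{\im m\phi}$ is a smooth function of spin weight $-s$ on the sphere.

We use the principal null tetrad formed by $\bl$, $\bn$, $\bfm$, $\overline\bfm$, where
\[
\bl=\partial_r+\frac{(r^2+a^2)\partial_t+a\Xi\partial_\phi}{\Delta},\qquad \bn=\frac{\Delta}{2\Sigma}(\bl-2\partial_r),
\]
\[
\bfm=\frac{\sqrt{\Delta_\theta}}{\sqrt2\,\overline\zeta}\Big(\partial_\theta+\im\frac{a\sin^2\theta\,\partial_t+\Xi\partial_\phi}{\Delta_\theta\sin\theta}\Big).
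\]
We write $D$ and $\delta$ for the derivatives along $\bl$ and $\bfm$. The spin coefficients we need are
\[
\rho=-\frac1\zeta,\quad \tau=-\frac{\im\sqrt P}{\sqrt2\,\Sigma},\quad \varpi=\frac{\im\sqrt P}{\sqrt2\,\zeta^2},\quad \beta=-\frac{(\sqrt P)'}{2\sqrt2\,\overline\zeta},\quad \alpha=\varpi-\overline\beta .
\]
With $\flat$ lowering indices, and products of covectors symmetrized, set
\begin{equation}\label{eq:Hertz}
\begin{aligned}
\mathcal H_1\Phi={}&-\bl^\flat(\delta+2\beta+\tau)\Phi+\bfm^\flat(D+\rho)\Phi,\\
\mathcal H_2\Phi={}&-\bl^\flat\bl^\flat(\delta+\overline\alpha+3\beta-\tau)(\delta+4\beta+3\tau)\Phi-\bfm^\flat\bfm^\flat(D-\rho)(D+3\rho)\Phi\\
&+\bl^\flat\bfm^\flat\big[(D+\overline\rho-\rho)(\delta+4\beta+3\tau)+(\delta-\overline\alpha+3\beta-\overline\varpi-\tau)(D+3\rho)\big]\Phi .
\end{aligned}
\end{equation}
We write $\mathcal H_s^M$ when the mass matters. If $\dot C[h]$ is the linearized Weyl tensor, the quantities
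\begin{equation}\label{eq:curv}
\mathfrak c_1[A]=dA(\bn,\bfm),\qquad \mathfrak c_2[h]=\dot C[h](\bn,\bfm,\bn,\bfm)
\end{equation}
are gauge invariant \cite{Teu}.

The following facts are classical; see \cite{Chr,KC,Wald}, and \cite{CM,DS} for a nonzero cosmological constant. They are local identities for the metric \eqref{eq:metric}, valid for any real $M$ and either sign of $r$.

\begin{proposition}\label{prop:Hertz}
Let $\mathcal R_{-s}\psi=0$ and $\mathcal AS=\lambda S$, and set $\Phi=\Delta^{s/2}\psi Se^{-\im\omega t+\im m\phi}$.
\begin{itemize}
\item[(1)] If $s=0$, then $(\Box_g+2)\Phi=0$. If $s=1$, then $\mathcal H_1\Phi$ solves the Maxwell equations. If $s=2$, then $\mathcal H_2\Phi$ solves the differential equation in \eqref{eq:Einstein}.
\item[(2)] Regarded as an operator on the tensor $\Phi\,(\bl\wedge\bfm)^{\otimes s}$, the map $\mathcal H_s$ is invariant under boosts and rotations of the tetrad. So $\mathcal H_s\Phi$ is smooth wherever this tensor and the principal null directions are smooth.
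\item[(3)] If $A(\bfm)=0$ and $h(\bfm,\cdot)=0$, then up to nonzero constant factors
\[
\mathfrak c_1[A]=(\delta-\tau+\beta+\overline\alpha)A(\bn),\qquad
\mathfrak c_2[h]=(\delta-\tau+\beta+3\overline\alpha)(\delta-\tau+2\beta+2\overline\alpha)h(\bn,\bn).
\]
\end{itemize}
\end{proposition}

Let $\Gamma=\int K\Delta^{-1}dr$, with the primitives chosen in \eqref{eq:star}. Thus $e^{-\im\omega t+\im m\phi-\im\Gamma}=e^{-\im\omega t_*+\im m\phi_*}$. The substitution
\begin{equation}\label{eq:psif}
\psi=\Delta^{-\sigma/2}e^{-\im\Gamma}f
\end{equation}
turns $\mathcal R_\sigma\psi=0$ into $Q_\sigma f:=\Delta f''+B_\sigma f'+C_\sigma f=0$, where
\begin{equation}\label{eq:Q}
\begin{aligned}
B_\sigma&=(1-\sigma)\Delta'-2\im K,\\
C_\sigma&=(2\sigma-1)\im K'+2(2\sigma-1)(\sigma-1)r^2-\sigma(1+a^2)-\lambda .
\end{aligned}
\end{equation}
We call $\psi$ \emph{ingoing} if $f$ is smooth on $[r_+,\infty)$.

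\subsection{Symmetries}
Let $\iota$ be the map $r\mapsto-r$. It extends to the reflection $z\mapsto-z$, which fixes $\scri$ pointwise.

\begin{lemma}\label{lem:sym}
\begin{itemize}
\item[(1)] The map $\iota$ is an isometry between the metrics \eqref{eq:metric} with masses $M$ and $-M$. It carries the vector $\bl$ of mass $-M$ to $2\Sigma\Delta^{-1}\bn$, and $\bfm$ to a smooth multiple of $\bfm$.
\item[(2)] If $\mathcal R_s\psi=0$ for the mass $M$, then $\mathcal R_{-s}(\psi\circ\iota)=0$ for the mass $-M$.
\item[(3)] If $\omega$ and $\lambda$ are real and $\mathcal R_{-s}\psi=0$, then $\mathcal R_s\overline\psi=0$.
\item[(4)] (Teukolsky--Starobinsky identity.) We have $\partial_r^{2s}Q_s=Q_{-s}\partial_r^{2s}$.
\end{itemize}
\end{lemma}

\begin{proof}
Under $(r,M)\to(-r,-M)$ the functions $\Delta$ and $K$ are unchanged, while $\Delta'$ and $K'$ change sign. This gives (1) and (2). Claim (3) is read off \eqref{eq:R}.

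For (4) we use the Leibniz rule. The coefficient of $f^{(2s+1)}$ in $(Q_sf)^{(2s)}$ is $2s\Delta'+B_s=B_{-s}$. For $s=1$ the remaining coefficients are
\[
\Delta''+2B_1'+C_1=C_{-1},\qquad B_1''+2C_1'=0,\qquad C_1''=0 .
\]
For $s=2$ they are
\[
6\Delta''+4B_2'+C_2=C_{-2},\qquad 4\Delta'''+6B_2''+4C_2'=0,\qquad \Delta''''+4B_2'''+6C_2''=0,
\]
and the last two vanish because $\deg B_2=3$ and $\deg C_2=2$.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $s\in\{1,2\}$ and $\Phi=z^{1-2s}\Theta$, with $\Theta$ of spin weight $-s$ and smooth up to $\scri$. Then $z^{2s-2}\mathcal H_s^M\Phi$ is smooth up to $\scri$. Its value on $\scri$ is given in terms of $\Theta|_\scri$ and $\partial_z\Theta|_\scri$ by a formula independent of $M$. For $s=2$ this value has no $dz^2$ component.
\end{lemma}

\begin{proof}
The mass enters only through $\widehat\Delta:=z^4\Delta=(1+a^2z^2)(1+z^2)-2Mz^3$. We have $D=z^2\widehat D$, where $\widehat D+\partial_z$ is smooth and tangent to the surfaces $z=\mathrm{const}$. The operator $z^{-1}\delta$ is also smooth and tangential. The objects
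\[
\bl^\flat,\quad z\bfm^\flat,\quad z^{-2}(\rho+z),\quad z^{-1}\alpha,\quad z^{-1}\beta,\quad z^{-2}\tau,\quad z^{-2}\varpi
\]
are smooth, and $\bfm^\flat$ has no $dz$ component. Near the axis one uses the frame $e^{\pm\im\phi}\bfm$, as Proposition \ref{prop:Hertz}(2) allows. Therefore
\[
(D+(2s-1)\rho)\Phi=z^{3-2s}\Theta_1,\qquad (\delta+2s\beta+(2s-1)\tau)\Phi=z^{2-2s}\Theta_2 .
\]
Here $\Theta_1=\widehat D\Theta+(2s-1)z^{-2}(\rho+z)\Theta$, and $\Theta_2$ is smooth and involves only $\Theta$ and its first tangential derivatives. Substituting in \eqref{eq:Hertz} gives
\[
\mathcal H_1\Phi=-\Theta_2\,\bl^\flat+\Theta_1\,z\bfm^\flat,\qquad
z^2\mathcal H_2\Phi=-2\Theta_1\,(z\bfm^\flat)^2+2\Theta_2\,\bl^\flat(z\bfm^\flat)+z\cdot(\text{smooth}).\qedhere
\]
\end{proof}

\section{Reformulation as a radial problem}\label{sec:reform}

We will see in \S\ref{subsec:outer} that $r\psi$ is a smooth function of $z$ up to $z=0$ for every solution of $\mathcal R_\sigma\psi=0$. Its value and first derivative at $z=0$ determine $\psi$. The rest of the paper after this section is devoted to the following statement.

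\begin{theorem}\label{th:radial}
Assume \ref{H1} and $r_+^2\ne a$. Fix $s\in\{0,1,2\}$ and $j,p\ge0$. For all large $m$ there are $\omega,\lambda\in\C$, a regular $S\ne0$ with $\mathcal AS=\lambda S$, and nonzero ingoing solutions $\psi_{\pm s}$ of $\mathcal R_{\pm s}\psi_{\pm s}=0$, such that $U_\pm(z)=r\psi_{\pm s}(r)$ satisfy
\begin{equation}\label{eq:quant}
U_+'(0)U_-(0)+U_+(0)U_-'(0)=0 .
\end{equation}
Moreover $\omega=\mu+\nu_*+o(1)$ and $\Im\omega=\varepsilon\,e^{-2Jm+O(\log m)}$. If $s=0$, then $U_+=U_-$, and $U_+(0)=0$ for odd $p$, while $U_+'(0)=0$ for even $p$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{th:radial} implies Theorems \ref{th:main} and \ref{th:lower}]
Under \ref{H2} we have $\varepsilon=1$. The case $s=0$ follows from Proposition \ref{prop:Hertz}(1). Let $s\in\{1,2\}$, put $E=Se^{-\im\omega t+\im m\phi}$, and define
\[
\Phi=\Delta^{s/2}\psi_{-s}E,\qquad \widetilde\Phi=c\,(\Delta^{s/2}\psi_sE)\circ\iota,\qquad
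T=\mathcal H_s^M\Phi-\iota^*\mathcal H_s^{-M}\widetilde\Phi .
\]
The constant $c$ is chosen below. By Lemma \ref{lem:sym}(1)--(2) and Proposition \ref{prop:Hertz}(1), $T$ solves the Maxwell equations if $s=1$ and the linearized Einstein equations if $s=2$.

\emph{Regularity.} Write $\psi_{\pm s}$ as in \eqref{eq:psif}, with smooth $f_{\pm s}$, and let $E_*=Se^{-\im\omega t_*+\im m\phi_*}$. The tensors which generate the two terms of $T$ are, up to smooth factors,
\[
f_{-s}E_*\,(\Delta\bl\wedge\bfm)^{\otimes s}\quad\text{and}\quad f_sE_*\,(\Sigma\Delta^{-1}\bn\wedge\bfm)^{\otimes s}.
\]
In the coordinates \eqref{eq:star} we have
\[
\Delta\bl=\Delta\partial_r+2(r^2+a^2)\partial_{t_*}+2a\Xi\partial_{\phi_*},\qquad 2\Sigma\Delta^{-1}\bn=-\partial_r .
\]
So both tensors are smooth at the horizon. They are smooth on the axis because $S$ is regular. By Proposition \ref{prop:Hertz}(2), $T$ is a mode of type $(\omega,m)$.

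\emph{Boundary condition.} Since $\widehat\Delta=1+O(z^2)$, we have
\[
z^{2s-1}\Phi=(1+O(z^2))\,U_-(z)E,\qquad z^{2s-1}\widetilde\Phi=-c\,(1+O(z^2))\,U_+(-z)E .
\]
The vectors $(U_-(0),U_-'(0))$ and $(U_+(0),-U_+'(0))$ are nonzero, and \eqref{eq:quant} says that they are parallel. We choose $c$ so that the two functions above agree to first order on $\scri$. By Lemma \ref{lem:boundary}, $z^{2s-2}T$ is smooth up to $\scri$. Its pullback to $\scri$ vanishes, because $\iota$ is the identity there.

For $s=1$ we take $A=T$. For $s=2$ the value of $z^2T$ on $\scri$ has the form $2\,dz\,\mathcal Y^\flat$, where $\mathcal Y$ is a vector field tangent to $\scri$ and the index is lowered with $z^2g$. Let $Z=z\mathcal Y$, multiplied by a cutoff in $z$ equal to $1$ near $\scri$. Then $z^2\mathcal L_Zg=\mathcal L_Z(z^2g)$ is smooth and equals $2\,dz\,\mathcal Y^\flat$ on $\scri$. Hence $h=T-\mathcal L_Zg$ is a mode which solves \eqref{eq:Einstein}, and $\mathfrak c_2[h]=\mathfrak c_2[T]$.

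\emph{The mode is not pure gauge.} The first term of $T$ is built from $\bl^\flat$ and $\bfm^\flat$, and the second from $\bn^\flat$ and $\bfm^\flat$. So $T$ vanishes when one argument is $\bfm$, and only the first term contributes when all arguments are $\bn$. By \eqref{eq:Hertz} and Proposition \ref{prop:Hertz}(3), $\mathfrak c_s[T]$ is a nonzero multiple of $\delta_{s-1}\cdots\delta_{-s}\Phi$, where at fixed $r$
\[
\delta_\kappa=-\frac{\sqrt P}{\sqrt2\,\overline\zeta}\Big(\partial_y-\frac{L+\kappa P'/2}{P}+\text{a function analytic on $[-a,a]$}\Big).
\]
As $y\to-a$, a nonzero element of the kernel of $\delta_\kappa$ behaves like $(a+y)^{(\kappa-m)/2}$, which is unbounded. On the other hand, $\Phi$ is $(a+y)^{(m+s)/2}$ times an analytic function near $y=-a$, and each factor lowers the exponent by at most $1/2$. So each $\delta_\kappa$ is applied to a function which is bounded near $y=-a$. It follows that $\mathfrak c_s[T]\not\equiv0$ at every $r$ with $\psi_{-s}(r)\ne0$.
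\end{proof}

\section{Spectrum of the angular operator}\label{sec:angular}

From now on we assume the hypotheses of Theorem \ref{th:radial}.

\begin{lemma}\label{lem:angular}
For large $m$ there is a function $\lambda(\nu)$, holomorphic near $\mathbb D$ and real for real $\nu$, such that $\mathcal AS=\lambda(\nu)S$ has a regular solution $S\neq0$ and
\begin{equation}\label{eq:lambda}
\lambda(\nu)=\mu^2+\mu\big[(1+a)(2j+1)-2a\nu\big]+o(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal A_\nu$ to display the dependence on $\nu$. Since $(a+y^2)^2-P=(1+a)^2y^2$, we have $\mathcal A_0-\mu^2=-\partial_yP\partial_y+\mathcal V$, where
\[
\mathcal V=\mathcal V_0+\frac{s\mu(a+y^2)P'+s^2P'^2/4}{P}-4s\mu y-(4s^2+2)y^2,\qquad \mathcal V_0=\frac{\mu^2(1+a)^2y^2}{P}.
\]
We have $P'=O(y)$. So for each $\eta>0$ there is $C_\eta$ such that $|\mathcal V-\mathcal V_0|\le\eta\mathcal V_0+C_\eta$ for large $\mu$.

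Let $H$ be the Friedrichs realization of $\mu^{-1}(\mathcal A_0-\mu^2)$ in $L^2(-a,a)$. The potential $\mathcal V_0$ has a single nondegenerate minimum, at $y=0$, and it tends to infinity at $\pm a$. By the harmonic approximation \cite{Simon} and min-max, the $i$-th eigenvalue of $H$ tends to the $i$-th eigenvalue of $-a^2\partial^2+(1+a)^2a^{-2}y^2$ on $\R$. This limit is $(1+a)(2i+1)$, for $i=0,1,\dots$. We also have $H+1\ge c(1+\mu y^2)$ for some $c>0$.

By \eqref{eq:KL},
\[
\mu^{-1}(\mathcal A_\nu-\mu^2)+2a\nu=H+\mathcal B_\nu ,
\]
where $\mathcal B_\nu$ is a multiplication operator, polynomial in $\nu$, with $|\mathcal B_\nu|\le C(y^2+\mu^{-1})$. Hence
\[
\|(H+1)^{-1/2}\mathcal B_\nu(H+1)^{-1/2}\|=O(\mu^{-1}).
\]
On a fixed small circle around $(1+a)(2j+1)$ the resolvents of $H+\mathcal B_\nu$ and $H$ therefore differ by $O(\mu^{-1})$. The Riesz projection has rank one and is holomorphic in $\nu$. This gives $\lambda(\nu)$ and \eqref{eq:lambda}. The eigenvalue is real for real $\nu$ by selfadjointness.

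The Frobenius exponents are $\pm(m-s)/2$ at $y=a$ and $\pm(m+s)/2$ at $y=-a$. A square integrable solution has the positive exponent at both ends, so it is regular.
\end{proof}

In what follows $\lambda=\lambda(\nu)$.

\section{Estimates for the ingoing solutions}\label{sec:radial}

\subsection{From the horizon to the barrier}
If $Q_\sigma f=0$, then $v=f'/(\mu f)$ satisfies
\[
\mu^{-1}\Delta v'+\Delta v^2-2\im kv-1=\mu^{-1}(c_1v+c_0).
\]
By \eqref{eq:Q} and \eqref{eq:lambda}, $c_0$ and $c_1$ are polynomials in $r$ with uniformly bounded coefficients, holomorphic in $\nu$. Set
\[
q=(1+a)\,r^{1/2}(r-r_0)^{1/2},\qquad v_0=\frac1{q-\im k}=\frac{q+\im k}{\Delta},\qquad \Psi(r)=\int_{r_0}^r\frac q\Delta\,dr .
\]
The two expressions for $v_0$ agree by \eqref{eq:basic}. We take $q>0$ for $r>r_0$, and continue it through the half plane $\varepsilon\Im r>0$ to a full neighborhood of $r_+$. Then $q=\im\varepsilon|q|$ on $[r_+,r_0)$ and $q(r_+)=-\im k(r_+)$. So $v_0$ is holomorphic near $r_+$, with $v_0(r_+)=\im/(2k(r_+))$.

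Since $\Delta v_0^2-2\im kv_0=1$, the difference $w=v-v_0$ solves
\begin{equation}\label{eq:Riccati}
\mu^{-1}\Delta w'+2qw=-\Delta w^2+\mu^{-1}\big(c_1(v_0+w)+c_0-\Delta v_0'\big).
\end{equation}

Consider a compact piecewise smooth path $\gamma$ which avoids $r_0$ and the zeros of $\Delta$. Call it \emph{progressive} if $\frac{d}{d\ell}\Re\Psi(\gamma(\ell))\ge c>0$, where $\ell$ is arc length. Along such a path \eqref{eq:Riccati} gives
\[
\frac{d|w|}{d\ell}\le-2c\mu|w|+C\mu|w|^2+C(1+|w|).
\]
Therefore
\begin{equation}\label{eq:progressive}
\text{$w=O(\mu^{-1})$ at the start of a fixed progressive path implies $w=O(\mu^{-1})$ along it.}
\end{equation}

\begin{lemma}\label{lem:horizon}
Fix a small $d>0$. For large $m$ and $\sigma=\pm s$ there is a solution $f_\sigma$ of $Q_\sigma f_\sigma=0$, smooth on $[r_+,\infty)$ and holomorphic in $\nu$, with $f_\sigma(r_+)=1$ and the following properties.
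\begin{itemize}
\item[(1)] On the arc $r=r_++de^{\im\varepsilon\vartheta}$, $0\le\vartheta\le\pi/4$, we have $w=O(\mu^{-1})$ and $\log f_\sigma=\mu\int_{r_+}^rv_0\,dr+O(1)$.
\item[(2)] We have $f_s^{(2s)}=C_*f_{-s}$, with $C_*=(-1)^s\big(\mu/(2k(r_+))\big)^{2s}(1+O(\mu^{-1}))$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat here a simple root $r_+$. The double root is treated in the Appendix. Let $\xi=r-r_+$ and multiply \eqref{eq:Riccati} by $\xi/\Delta$. We get
\[
\mu^{-1}\xi w'+\mathsf c(\xi)w=-\xi w^2+\mu^{-1}(\widetilde c_1w+\widetilde c_0),\qquad \mathsf c=2q\xi/\Delta ,
\]
with $\widetilde c_0,\widetilde c_1$ holomorphic and uniformly bounded near $\xi=0$. The number $\mathsf c(0)$ is nonzero and purely imaginary.

We work in the Banach algebra of power series $\sum w_n\xi^n$ with norm $\sum|w_n|d^n$. The operator $\mu^{-1}\xi\partial_\xi+\mathsf c(0)$ multiplies $\xi^n$ by $n/\mu+\mathsf c(0)$. So its inverse has norm at most $|\mathsf c(0)|^{-1}$. For small $d$ we have $\|\mathsf c-\mathsf c(0)\|\le|\mathsf c(0)|/2$. The contraction principle in a ball of radius $C/\mu$ then gives a solution $w$, holomorphic in $\nu$.

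Set $f_\sigma=\exp(\mu\int_{r_+}^r(v_0+w))$ and continue it by the linear equation. This proves (1).

The exponents of $Q_{-s}$ at $r_+$ are $0$ and $-s+2\im K(r_+)/\Delta'(r_+)$. The second is not real for large $m$, so every solution holomorphic at $r_+$ is a multiple of $f_{-s}$. By Lemma \ref{lem:sym}(4) this applies to $f_s^{(2s)}$. By the Cauchy estimates for $v$, the multiple is
\[
f_s^{(2s)}(r_+)=(\mu v_0(r_+))^{2s}(1+O(\mu^{-1})).\qedhere
\]
\end{proof}

Let $\psi_\sigma$ be the ingoing solution obtained from $f_\sigma$ by \eqref{eq:psif}. Fix $r_1>r_0$.

\begin{lemma}\label{lem:barrier}
At $r=r_1$ we have $\psi_\sigma\ne0$ and $\psi_\sigma'/\psi_\sigma=\mu q/\Delta+O(1)$. For real $\nu$ we also have $\log|\psi_\sigma(r_1)|=\mu\Psi(r_1)+O(1)$.
\end{lemma}

\begin{proof}
We construct a progressive path from the arc of Lemma \ref{lem:horizon} to $r_1$. Let $\varepsilon=1$; for $\varepsilon=-1$ take the mirror image.

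The function $\Psi$ maps $[r_++d,r_0)$ into the negative imaginary axis, and $(r_0,r_1]$ into the positive real axis. Near $r_0$ it equals $c(r-r_0)^{3/2}(1+O(r-r_0))$ with $c>0$. Thus $\Psi^{2/3}$ is holomorphic near $[r_++d,r_1]$, and it is real with positive derivative on this segment. It is therefore conformal on a neighborhood of the segment. The upper half of that neighborhood corresponds to $0\le\arg\Psi\le3\pi/2$.

For small $\eta>0$ there is a point $r_\eta$ of the arc, close to $r_++d$, with $\Re\Psi(r_\eta)=-2\eta$. In the $\Psi$ plane consider the polygon with vertices
\[
\Psi(r_\eta),\qquad -\eta+\im\eta,\qquad \eta,\qquad \Psi(r_1).
\]
It avoids $0$, it stays in the above sector, and its real part increases at a positive rate. For a fixed small $\eta$ it is the image of a progressive path in the neighborhood.

By \eqref{eq:progressive}, $w=O(\mu^{-1})$ along this path. The path is homotopic to the real segment without crossing a zero of $\Delta$. So at $r_1$
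\[
f_\sigma'/f_\sigma=\mu v_0+O(1),\qquad \log f_\sigma=\mu\int_{r_+}^{r_1}v_0\,dr+O(1).
\]
The integral may be taken along the real axis. There $\Re v_0=0$ on $(r_+,r_0)$, and $\Re v_0=q/\Delta$ beyond $r_0$. The claims now follow from \eqref{eq:psif}, since $\Gamma$ is real for real $\nu$.
\end{proof}

\subsection{Near the conformal boundary}\label{subsec:outer}
Let $x=\int_r^\infty\Delta^{-1/2}dr=z+O(z^3)$, and let $u=\Delta^{1/4}\psi=(1+O(z^2))\,r\psi$. The equation $\mathcal R_\sigma\psi=0$ becomes $u_{xx}=V_\sigma u$, where
\[
V_\sigma=\lambda-\frac{K^2}\Delta+\im\sigma\Big(\frac{K\Delta'}\Delta-2K'\Big)+s^2\Big(\frac{\Delta'^2}{4\Delta}-4r^2\Big)+\Big(\frac{\Delta''}4-\frac{\Delta'^2}{16\Delta}-2r^2\Big).
\]
Each bracket is smooth up to $x=0$, and the first one is $O(\mu x)$. This justifies the assertions made before Theorem \ref{th:radial}. By \eqref{eq:basic}, \eqref{eq:KL} and \eqref{eq:lambda}, on $0\le x\le x(r_1)$ we have
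\[
V_\sigma=\mu^2\frac{q^2}{\Delta}+\mu(1+a)\big[2j+1-2\nu+O(x)+o(1)\big].
\]
The square bracket has bounded $x$ derivatives of all orders.

We rescale by $X=\sqrt{\mu(1+a)}\,x$ and let $X_1\asymp\sqrt\mu$ correspond to $r_1$. The equation becomes
\begin{equation}\label{eq:scaled}
u_{XX}=\big[b(X)^2+2j+1-2\nu+O(x)+o(1)\big]u,\qquad b=\Big(\frac{\mu}{1+a}\Big)^{1/2}\frac q{\sqrt\Delta}.
\end{equation}
The function $q/\sqrt\Delta=(1+a)x+O(x^2)$ is smooth, and it is positive for $0<x\le x(r_1)$. So on $[0,X_1]$ we have $b\ge cX$ and $|b_X|\le C$, and $b\to X$ locally uniformly.

The limit equation is
\begin{equation}\label{eq:Weber}
\We_{XX}=(X^2+2j+1-2\nu)\We .
\end{equation}
Its solution decaying at $+\infty$ is the parabolic cylinder function $\We(X,\nu)=D_{\nu-j-1}(\sqrt2X)$. It is entire in $\nu$ and real for real $\nu$.

\begin{lemma}\label{lem:outer}
There is $X_0>0$, independent of $m$, such that $\We$ and $\psi_{\pm s}$ do not vanish at $X=X_0$ for large $m$ and $\nu\in\mathbb D$. Let $u_\sigma$ be the multiple of $\Delta^{1/4}\psi_\sigma$ with $u_\sigma(X_0)=\We(X_0,\nu)$. Then:
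\begin{itemize}
\item[(1)] $u_\sigma$ is holomorphic in $\nu$, and $u_\sigma\to\We$ in $C^1([0,X_0])$;
\item[(2)] at $X=X_0$ we have $\psi_{-s}/\psi_s\to(2k(r_+))^{2s}>0$;
\item[(3)] at $X=X_0$ and for real $\nu$ we have $\log|\psi_s|=Jm+O(\log m)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $u=\Delta^{1/4}\psi_\sigma$ write $-u_X/u=b+e$. By \eqref{eq:scaled},
\[
e_X=2be+e^2+O(1),
\]
and by Lemma \ref{lem:barrier}, $e(X_1)=O(1/X_1)$. Choose $C_1$ large and then $X_0$ large. At a point $X\ge X_0$ where $|e|=C_1/X$ we have
\[
|e|_X\ge2cC_1-C_1^2X_0^{-2}-C>0 .
\]
Integrating from $X_1$ downwards, we conclude that $u\ne0$ and
\begin{equation}\label{eq:e}
|u_X/u+b|\le C_1/X\qquad\text{on }[X_0,X_1].
\end{equation}
Increasing $X_0$, we also have $\We(X_0,\nu)\neq0$ on $\mathbb D$.

(1) The Cauchy data of $u_\sigma$ at $X_0$ are bounded by \eqref{eq:e}. Take any sequence $m\to\infty$ along which $\nu$ and these data converge. The limit solves \eqref{eq:Weber} and satisfies \eqref{eq:e} with $b=X$ on $[X_0,\infty)$. So it decays at infinity, and by the normalization it equals $\We$. This proves (1). By \eqref{eq:scaled}, all $X$ derivatives of $u_\sigma$ are also bounded near $X_0$.

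(2) By Lemma \ref{lem:horizon}(2) and \eqref{eq:psif},
\[
C_*\psi_{-s}=\Delta^{s/2}(\partial_r+\im K/\Delta)^{2s}\big(\Delta^{s/2}\psi_s\big).
\]
Near $X_0$ we have $r\asymp\sqrt\mu$, $|K/\Delta|\asymp1$ and $\partial_r=-\sqrt{\mu(1+a)/\Delta}\,\partial_X$. So each derivative $\partial_r$, whether it falls on $u_s$ or on a coefficient, gains a factor $\mu^{-1/2}$. Therefore
\[
C_*\frac{\psi_{-s}}{\psi_s}=\Delta^s\Big(\frac{\im K}\Delta\Big)^{2s}(1+o(1))=(-1)^s\mu^{2s}(1+o(1)).
\]
Inserting the value of $C_*$ gives (2).

(3) By \eqref{eq:e},
\[
\log\Big|\frac{u(X_0)}{u(X_1)}\Big|=\int_{X_0}^{X_1}b\,dX+O(\log m)=\mu\int_{r_1}^\infty\frac q\Delta\,dr+O(\log m).
\]
Add the estimate of Lemma \ref{lem:barrier}, and use $\mu\Psi(\infty)=Jm$.
\end{proof}

\section{The Fermi golden rule}\label{sec:FGR}

Condition \eqref{eq:quant} is equivalent to the vanishing of the holomorphic function
\[
F(\nu)=\partial_X(u_su_{-s})\big|_{X=0}.
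\]
By Lemma \ref{lem:outer}, $F$ converges uniformly on $\mathbb D$ to $F_\infty=2\We\We_X|_{X=0}$. The zeros of $F_\infty$ are the Dirichlet and Neumann levels of the harmonic oscillator on the half line, so the only one in $\mathbb D$ is $\nu_*$. At $\nu_*$ we have $\We_X(0)=0$ if $p$ is even, and $\We(0)=0$ if $p$ is odd.

Differentiating \eqref{eq:Weber} in $\nu$ and integrating gives
\[
(\We\,\partial_\nu\We_X-\We_X\,\partial_\nu\We)\big|_{X=0}=2\int_0^\infty\We^2dX .
\]
Hence
\begin{equation}\label{eq:Fprime}
F_\infty'(\nu_*)=4(-1)^p\int_0^\infty\We(X,\nu_*)^2\,dX\ne0 .
\end{equation}
By Hurwitz's theorem, $F$ has a zero $\nu_m\to\nu_*$. The estimates so far do not determine the sign of $\Im\nu_m$. We obtain it from the flux through the horizon.

\begin{lemma}\label{lem:FGR}
For real $\nu\in\mathbb D$ let
\[
\mathfrak d=\Big(\frac{\partial_X\overline u_{-s}}{\overline u_{-s}}-\frac{\partial_Xu_s}{u_s}\Big)\Big|_{X=X_0}.
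\]
Then $\mathfrak d=\im\varepsilon|\mathfrak d|(1+o(1))$ and $|\mathfrak d|=e^{-2Jm+O(\log m)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sym}(3), $\psi_s$ and $\overline\psi_{-s}$ solve the same equation. So their Wronskian is independent of $r$. By \eqref{eq:psif} it equals
\[
\mathcal F=\Delta\big(\psi_s\overline\psi{}'_{-s}-\psi_s'\overline\psi_{-s}\big)
=\Delta\big(f_s\overline f{}'_{-s}-f_s'\overline f_{-s}\big)+(s\Delta'+2\im K)f_s\overline f_{-s}.
\]
Evaluating at the horizon,
\[
\mathcal F=s\Delta'(r_+)+2\im K(r_+)=-2\im\varepsilon\mu|k(r_+)|(1+o(1)).
\]
Evaluating at $X_0$,
\[
\mathfrak d=-\frac{\mathcal F}{\sqrt{\mu(1+a)\Delta}\;\psi_s\overline\psi_{-s}} .
\]
By Lemma \ref{lem:outer}(2), $\psi_s\overline\psi_{-s}=(2k(r_+))^{2s}|\psi_s|^2(1+o(1))$ at $X_0$. This gives the phase of $\mathfrak d$. Its modulus follows from Lemma \ref{lem:outer}(3).
\end{proof}

\subsection{Proof of Theorem \ref{th:radial}}
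The function $F_\infty$ is real on the real axis and changes sign at $\nu_*$. So $\Re F$ has a real zero $\nu_m^0\to\nu_*$. We compute $F$ at $\nu=\nu_m^0$.

Let $\chi$ be the solution of \eqref{eq:scaled}, for $\sigma=s$, with $\chi(X_0)=0$ and $\chi_X(X_0)=\We(X_0,\nu)$. The functions $u_s$ and $\overline u_{-s}$ solve this same equation and have the same value at $X_0$. Hence $\overline u_{-s}=u_s+\mathfrak d\chi$, and
\begin{equation}\label{eq:Fsplit}
F=\partial_X|u_s|^2\big|_{X=0}+\overline{\mathfrak d}\;\partial_X(u_s\overline\chi)\big|_{X=0}.
\end{equation}
The first term is real. The function $\chi$ converges in $C^1([0,X_0])$ to a real solution $\chi_\infty$ of \eqref{eq:Weber} with $\nu=\nu_*$, and
\[
\We\,\partial_X\chi_\infty-\We_X\chi_\infty=\We(X_0,\nu_*)^2 .
\]
At $X=0$ one of the two products on the left vanishes, according to the parity of $p$. Thus
\[
\partial_X(u_s\overline\chi)\big|_{X=0}\to(-1)^p\We(X_0,\nu_*)^2 .
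\]
Since $\Re F(\nu_m^0)=0$, Lemma \ref{lem:FGR} and \eqref{eq:Fsplit} give
\[
F(\nu_m^0)=-\im\varepsilon(-1)^p\,|\mathfrak d|\,\We(X_0,\nu_*)^2(1+o(1)).
\]
On the other hand, $F(\nu_m)=0$, and $F'\to F_\infty'$ uniformly near $\nu_*$. So
\[
F(\nu_m^0)=(\nu_m^0-\nu_m)\big(F_\infty'(\nu_*)+o(1)\big).
\]
Using \eqref{eq:Fprime} and the fact that $\nu_m^0$ is real, we obtain the golden rule
\begin{equation}\label{eq:FGR}
\Im\nu_m=\varepsilon\,|\mathfrak d|\,\frac{\We(X_0,\nu_*)^2}{4\int_0^\infty\We(X,\nu_*)^2dX}\,(1+o(1))=\varepsilon\,e^{-2Jm+O(\log m)}.
\end{equation}

We take $\omega=\mu+\nu_m$ and $\lambda=\lambda(\nu_m)$, with $S$ from Lemma \ref{lem:angular}. If $s=0$, then $F=2u_0\,\partial_Xu_0|_{X=0}$, and Lemma \ref{lem:outer}(1) shows which factor vanishes. This proves Theorem \ref{th:radial}, and with it Theorems \ref{th:main} and \ref{th:lower} and Remark \ref{rem:sharp}. \qed

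\appendix
\section{Degenerate horizons}

We prove Lemma \ref{lem:horizon} when $r_+$ is a double root. By Remark \ref{rem:extremal}, $\varepsilon=1$. With $\xi=r-r_+$ we have
\[
q/\Delta=\im c\,\xi^{-2}(1+O(\xi)),\qquad c>0 .
\]
Take $d$ small. On the ray $\xi=\ell e^{\im\pi/4}$, $0<\ell\le d$, we then have $\frac d{d\ell}\Re\Psi\ge c'/|\Delta|$ with $c'>0$.

Along this ray we solve \eqref{eq:Riccati} in the form
\[
w(r)=\int_{r_+}^re^{-2\mu(\Psi(r)-\Psi(\tilde r))}\big[-\mu\Delta w^2+c_1(v_0+w)+c_0-\Delta v_0'\big](\tilde r)\,\frac{d\tilde r}{\Delta(\tilde r)} .
\]
The integral of the modulus of the exponential against $|d\tilde r/\Delta|$ is $O(\mu^{-1})$. So the right hand side is a contraction on a ball of radius $C/\mu$ in the supremum norm. The fixed point is holomorphic in $\nu$. Set $f_\sigma=\exp(\mu\int_{r_+}^r(v_0+w))$ and continue it by the linear equation.

The arc $\xi=de^{\im\vartheta}$, followed from $\vartheta=\pi/4$ to $\vartheta=0$, is progressive, because
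\[
\Re(-\im\xi q/\Delta)=c\,d^{-1}\cos\vartheta+O(1)
\]
with the last term bounded as $d\to0$. Claim (1) now follows from \eqref{eq:progressive}.

For fixed $m$ and $\nu$, the point $1/\xi=\infty$ is an irregular singularity of rank one of $Q_\sigma$. The two formal solutions have exponential factors $1$ and $e^{\Lambda/\xi}$, where
\[
\Lambda=-4\im K(r_+)/\Delta''(r_+),\qquad \arg\Lambda=\pi/2+O(\mu^{-1}).
\]
The first formal solution is a power series in $\xi$. By \cite[Ch.~7, \S2]{Olver}, there is a solution asymptotic to this series in $|\arg(\Lambda/\xi)|\le\pi$, and every solution independent of it is unbounded on our ray.

Since $f_\sigma\to1$ along the ray, $f_\sigma$ is that solution. The sector contains $|\arg\xi|\le\pi/3$, so the expansion can be differentiated both on the ray and on the positive axis. In particular $f_\sigma$ is smooth on $[r_+,\infty)$.

The function $f_s^{(2s)}$ is bounded on the ray and solves $Q_{-s}f=0$. So it is a multiple of $f_{-s}$. Finally, the Taylor coefficients of $w$ at $r_+$ are determined recursively by \eqref{eq:Riccati}. Since $\Delta=O(\xi^2)$, the $n$-th coefficient is multiplied by $2q(r_+)+O(\mu^{-1})$ at the $n$-th step. Hence each coefficient is $O(\mu^{-1})$, and
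\[
f_s^{(2s)}(r_+)=(\mu v_0(r_+))^{2s}(1+O(\mu^{-1})).
\]
This is claim (2). \qed

\end{document}
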